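# Arithmetic Riemann–Roch for the Cappell–Miller torsion in every dimension and rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cappell and Miller attached a complex-valued holomorphic torsion to every connection with curvature of type (1,1). Riemann–Roch formulas for it were known for flat bundles on curves. We express this torsion, phase included, in terms of self-adjoint data on every compact Kähler manifold. We obtain a global anomaly formula, a curvature theorem for families, and an arithmetic Riemann–Roch theorem in $\mathbb C/\pi i\mathbb Z$. All three hold in every dimension and rank, and the connection need not be flat.

## 1. Introduction

The Quillen metric satisfies the anomaly and curvature formulas of Bismut–Gillet–Soulé [BGS] and the arithmetic Riemann–Roch theorem of Gillet–Soulé [GS2]. Cappell and Miller [CM] extended the Quillen metric to non-unitary connections and conjectured that such results have complex-valued analogues. The best previous results that I know are the following.

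* Liu and Yu [LY] computed the dependence of the torsion on the Kähler metric, in every dimension.
* Freixas i Montplet and Wentworth [FW] treated **flat line bundles on curves**. They proved compatibility with Deligne's isomorphism. On arithmetic surfaces with a section, they computed twelve times the degree of the determinant of cohomology in $\mathbb C/\pi i\mathbb Z$ [FW, Theorem 1.3].
* Eriksson, Freixas i Montplet and Wentworth [EFW, Theorem G] proved compatibility with Deligne's isomorphism for **irreducible flat bundles of any rank on curves**.

Theorem 1 below extends the arithmetic Riemann–Roch theorem of [FW] to all dimensions, all ranks and all connections of type (1,1). It needs no section and has no factor 12. Theorems 2 and 3 are statements about the determinant lines themselves, in the same generality. They include the conjectured analogues of the bundle anomaly formula and the curvature theorem of [BGS]. In dimension at least two we construct complex intersection numbers, but not complex metrics on algebraic intersection bundles.

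The proofs in [FW] and [EFW] use analytic continuation from the unitary locus of a connected moduli space. This fails in higher dimension, where non-unitary local systems can be rigid. We pass instead through non-integrable connections. The main new step is Proposition 6. It identifies the determinant of cohomology with the determinant line of a non-self-adjoint Dirac operator when only the (0,1)-part of the connection is integrable, and shows that the identification is parallel. We combine it with the Bismut–Freed holonomy theorem. Deformations from unitary to non-unitary connections also appear, for eta invariants, in [MZ].

## 2. Definitions and results

Throughout, $M$ is a compact Kähler manifold of pure dimension $n$, and $T$ is its tangent bundle with the Chern connection. Chern forms are computed from $\frac{i}{2\pi}$ times the curvature. The $L^2$ products and Quillen metrics are normalised as in [GS2].

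### 2.1. Pairs and their torsion

For a smooth complex vector bundle $V$, put $V^\dagger=\overline V^{\,*}$. A connection $\nabla$ on $V$ induces a connection $\nabla^\dagger$ on $V^\dagger$, with complex conjugate Chern forms.

A *pair* $(E,F,h)$ consists of two holomorphic vector bundles and a smooth nondegenerate pairing $h:E\times F\to\mathbb C$, linear in $E$ and antilinear in $F$. It identifies $E$ with $F^\dagger$. There is a unique connection $\nabla_h$ on $E$ with
$$\nabla_h^{0,1}=\bar\partial_E,\qquad (\nabla_h^\dagger)^{0,1}=\bar\partial_F .$$
Its curvature has type (1,1). Conversely, every connection with curvature of type (1,1), in particular every flat connection, comes from a pair [CM, §3].

For any connection $\nabla$ on $V$, put $A^q=\Omega^{0,q}(M,V)$, and let $\bar\partial:A^q\to A^{q+1}$ be induced by $\nabla^{0,1}$. There is an $L^2$ pairing between forms with values in $V$ and in $V^\dagger$. Let $\delta:A^{q+1}\to A^q$ be the adjoint of the operator $\bar\partial$ of $\nabla^\dagger$. It is a complex affine function of $\nabla^{1,0}$. Put
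$$D=\bar\partial+\delta,\qquad \Delta=\bar\partial\delta+\delta\bar\partial .$$

Let $b>0$ not be the real part of an eigenvalue of the operator under consideration. Put $f_z(\mu)=\mu^{-z}$ for $\operatorname{Re}\mu>b$, and $f_z(\mu)=0$ for $\operatorname{Re}\mu<b$. Let $W_b$ be the sum of the generalised eigenspaces of $D^2$ with $\operatorname{Re}\mu<b$, and set
$$\zeta_b(z)=\sum_q(-1)^q q\operatorname{Tr}\big(f_z(\Delta)\,|\,A^q\big).$$

Write $\operatorname{Det}W=\det W^+\otimes(\det W^-)^{-1}$ for a $\mathbb Z/2$-graded space $W$, and $\lambda(E)=\operatorname{Det}H^\bullet(M,E)$. For $\nabla_h$ we have $D^2=\Delta$, and $W_b$ is a finite-dimensional complex computing $H^\bullet(M,E)$. So $\lambda(E)\cong\operatorname{Det}W_b$, and similarly for $F$. The $L^2$ pairing therefore gives a pairing $(\ ,\ )_b$ of $\lambda(E)$ with $\lambda(F)$. Define
$$Q_h(s,s')=e^{-\zeta_b'(0)}(s,s')_b .$$
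This is independent of $b$. The Cappell–Miller torsion is the element of $\lambda(E)\otimes\overline{\lambda(F)}$ on which $Q_h$ equals 1, up to the sign convention for determinants of complexes. Our convention is fixed in §4. If $E=F$ and $h$ is a Hermitian metric, $Q_h$ is the Quillen metric $(\ ,\ )_Q$.

### 2.2. Chern–Simons invariants

A *path* is a bundle with connection on $M\times[0,1]$ that is pulled back from $M$ near each end. A *loop* is a bundle with connection on $M\times S^1$. The *segment* $[\nabla,\nabla']$ is the path $(1-t)\nabla+t\nabla'$, trivial in the $t$-direction and reparametrised to be constant near the ends. The same terms apply to tuples of bundles.

Let $P(T,V_1,\dots,V_k)$ be a rational polynomial in Chern classes, homogeneous of degree $n+1$. Call it *integral* if $\int_ZP(TZ,V_1,\dots,V_k)\in\mathbb Z$ for every closed stably complex manifold $Z$ of real dimension $2n+2$ and all bundles $V_j$. Polynomials with integer coefficients are integral. By the index theorem, so is
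$$\mathrm{RR}=[\operatorname{Td}(T)\operatorname{ch}(V)]_{n+1}.$$

Give $M\times S^1$ the stable complex structure of the boundary of $M\times\text{disc}$, with connection $\nabla^T\oplus\text{trivial}$. The complex bordism of $\prod BU(r_j)$ vanishes in odd degrees. Hence every loop $\ell$ bounds a stably complex manifold $Z$ over which all bundles and connections extend. The Cheeger–Simons invariant [CS]
$$\mathrm{CS}_P(\ell)=\int_ZP\ \in\ \mathbb C/\mathbb Z$$
is well defined for integral $P$. It is real for unitary loops. If two loops have the same underlying bundles, the difference of their invariants is the integral over $M\times S^1$ of a transgression form, which vanishes wherever the connections agree.

We use two constructions.

* Suppose both ends of a path $\gamma$ carry parallel Hermitian metrics. Close $\gamma$ to a loop $\ell$ by a path that is unitary for a metric extending those at the ends. Put $v_P(\gamma)=2\pi\operatorname{Im}\mathrm{CS}_P(\ell)$.
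* Let $h,h'$ be two pairings of the same $E,F$. The loop $\ell(h,h')$ is the segment $[\nabla_h,\nabla_{h'}]$ on $E$, followed by the segment $[\nabla_{h'},\nabla_h]$ on $F^\dagger$. The bundles are glued by $h'$ in the middle and by $h$ at the end.

### 2.3. The arithmetic theorem

Let $K$ be a number field. Let $\mathcal X$ be a regular integral scheme, flat and projective over $\mathcal O_K$, of relative dimension $n$. Put $M=\bigsqcup_{\tau:K\to\mathbb C}M_\tau$, where $M_\tau=\mathcal X_\tau(\mathbb C)$. Fix a Kähler metric invariant under complex conjugation $\sigma$.

An *arithmetic pair* $\mathbf E=(E,F,h)$ consists of vector bundles $E,F$ on $\mathcal X$ and a pairing $h$ on $M$. We do not require $h$ to equal its conjugate $h^\sigma(e,f)=\overline{h(\sigma e,\sigma f)}$. Following [FW], choose nonzero rational sections $s,s'$ of the determinants of cohomology of $E,F$ over $\mathcal O_K$, and put
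$$\deg^\sharp\lambda(\mathbf E)=\sum_{\mathfrak p}\operatorname{ord}_{\mathfrak p}(s\otimes s')\log N\mathfrak p-\sum_\tau\log Q_{h,\tau}(s,s')\ \in\ \mathbb C/\pi i\mathbb Z .$$
By the product formula this is independent of $s,s'$. If $K$ is totally imaginary, it is well defined modulo $2\pi i\mathbb Z$.

The intersection numbers involve no spectral theory. Let $\mathbf E$ be an arithmetic pair or a tuple of them, and let $P$ be integral. Choose $\sigma$-invariant Hermitian metrics on $E,F$, with Chern connections $\nabla^E,\nabla^F$. Let $\gamma_h$ be the segment $[\nabla^E,\nabla_h]$ followed by $[\nabla_h,(\nabla^F)^\dagger]$. Define
$$\langle P(\mathbf E)\rangle=\widehat{\deg}\,\widehat P(\overline E)+\widehat{\deg}\,\widehat P(\overline F)+v_P(\gamma_h)+\pi i\,\mathrm{CS}_P(\ell(h,h^\sigma))\ \in\ \mathbb C/\pi i\mathbb Z. \tag{1}$$
Here $\widehat P$ is the Gillet–Soulé class [GS1], in which $T$ stands for the Hermitian virtual tangent bundle of $\mathcal X/\mathcal O_K$.

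If $K$ is totally imaginary, let $M^+$ contain one $M_\tau$ from each conjugate pair. Replacing the last term of (1) by $2\pi i\operatorname{Re}\mathrm{CS}_P(\ell(h,h^\sigma)|_{M^+})$ lifts the number to $\mathbb C/2\pi i\mathbb Z$.

We prove in §5 that these numbers are independent of all choices, and that they equal the intersection numbers of [FW] in the setting of that paper.

**Theorem 1 (arithmetic Riemann–Roch).** *For every arithmetic pair $\mathbf E$,*
$$\deg^\sharp\lambda(\mathbf E)=\big\langle[\operatorname{Td}(T)\operatorname{ch}(\mathbf E)]_{n+1}\big\rangle-\int_M\operatorname{ch}(E)\operatorname{Td}(T)R(T)\quad\text{in }\mathbb C/\pi i\mathbb Z .$$
*If $K$ is totally imaginary, the equality holds in $\mathbb C/2\pi i\mathbb Z$.*

Here $R$ is the additive class of Gillet–Soulé associated with the series
$$\sum_{m\text{ odd}}\Big(2\zeta'(-m)+\zeta(-m)\big(1+\tfrac12+\dots+\tfrac1m\big)\Big)\frac{x^m}{m!}.$$

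### 2.4. The analytic theorems

Let $(E,F,h)$ be a pair on a compact Kähler manifold, and choose a Hermitian metric on $E$. Together with $h$, it identifies $F$ with $E$ as a smooth bundle, and so gives $F$ a metric. Let $\nabla_0,\nabla_1$ be the Chern connections of $E,F$. Let $\triangle$ be the oriented affine triangle of connections with vertices $\nabla_0,\nabla_h,\nabla_1$. It defines a connection $\nabla_\triangle$ over $M\times\triangle$, trivial along $\triangle$. Put
$$\kappa=\int_{M\times\triangle}\operatorname{Td}(T)\operatorname{ch}(\nabla_\triangle).$$
Bismut–Freed parallel transport along the unitary segment $[\nabla_0,\nabla_1]$ gives an isometry $\Pi:\lambda(E)\to\lambda(F)$ for the Quillen metrics (see §4).

**Theorem 2.**

*(a) (Comparison.)* $\ Q_h(s,s')=e^{2\pi i\kappa}\,(\Pi s,s')_Q$.

*(b) (Global anomaly.) For any two pairings $h,h'$ of $E$ with $F$, homotopic or not,*
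$$Q_{h'}=\exp\big(2\pi i\,\mathrm{CS}_{\mathrm{RR}}(\ell(h,h'))\big)\,Q_h .$$

Now let $p:\mathcal M\to S$ be a proper holomorphic submersion with $\mathcal M$ Kähler, and let $T$ be the relative tangent bundle. A segment $[\nabla,\nabla']$ over $\mathcal M$ gives a 2-form $\Omega=[p_*(\operatorname{Td}(T)\operatorname{ch})]^{(2)}$ on $S\times[0,1]$. Put $c(\nabla,\nabla')=\int_0^1\iota_{\partial_t}\Omega\,dt$.

**Theorem 3 (families).** *Let $(E,F,h)$ be a pair on $\mathcal M$. Then $Q_h$ is smooth, so $(\lambda(E),\lambda(F),Q_h)$ is a pair on $S$. Let $\nabla_0$ be the Chern connection of any metric on $E$, and let $\nabla^{Q}$ be the Chern connection of the resulting Quillen metric. Then*
$$\nabla_{Q_h}=\nabla^Q-2\pi i\,c(\nabla_0,\nabla_h),\qquad c_1(\nabla_{Q_h})=\big[p_*\big(\operatorname{Td}(T)\operatorname{ch}(\nabla_h)\big)\big]^{(2)}.$$

## 3. The determinant line of an arbitrary connection

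The operators $D^2$ and $\Delta$ differ from a self-adjoint Laplacian by operators of order one. We use the following standard facts about such an operator $L$ ([Se], [CM], [BGV, Ch. 2]).

* Its spectrum is discrete. It lies, locally uniformly in parameters, inside a parabola around the positive axis. The spectral projector $P_b$ for $\operatorname{Re}\mu<b$ is smoothing and has finite rank.
* For a differential operator $C$, the operator $Cf_z(L)$ is of trace class when $\operatorname{Re}z\gg0$. Its trace extends meromorphically, with at most simple poles, and is regular at $z=0$.
* In a smooth or holomorphic family, $P_b$ and the Laurent coefficients of this trace are smooth or holomorphic, respectively, wherever $b$ is admissible. Moreover $\big(\operatorname{Tr}f_z(L)\big)^{\boldsymbol\cdot}=-z\operatorname{Tr}\big(\dot Lf_{z+1}(L)\big)$.

For an isomorphism $u:W'^+\to W'^-$, *stabilisation by $u$* is the isomorphism
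$$\operatorname{Det}W\to\operatorname{Det}(W\oplus W'),\qquad x\otimes y^{-1}\mapsto(x\wedge e)\otimes(y\wedge ue)^{-1},$$
where $0\ne e\in\det W'^+$. Successive stabilisations commute and compose to stabilisation by the direct sum. Replacing $u$ by $uv$ multiplies the map by $(\det v)^{-1}$.

Let $(V,\nabla)$ be a bundle with connection on $M\times S$, with $S$ a smooth manifold. The $S$-components of $\nabla$ give a connection on the bundle of spaces $A^\bullet$. A dot denotes covariant differentiation.

For $b<c$, write $W_c=W_b\oplus W_{(b,c)}$. On $W_{(b,c)}$ put $U=D(D^2)^{-1/2}$, using the principal square root, so that $U^2=1$. Glue the lines $\operatorname{Det}W_b$ by stabilisation by $U^+$, the restriction of $U$ to the even part. This gives a line bundle $\mathcal L$ on $S$. We write $\mathcal L_\nabla$ for the line attached to a single connection on $M$.

The projector $P_b$ induces a connection $\nabla^{\rm pr}$ on $\operatorname{Det}W_b$. Put
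$$\beta_b=-\tfrac12\operatorname*{FP}_{z=0}\operatorname{Str}\big(D\dot D\,f_{z+1}(D^2)\big),$$
where FP is the constant Laurent coefficient.

**Lemma 4.** *The connections $\nabla^{\rm pr}+\beta_b$ glue to a connection on $\mathcal L$. The $L^2$ pairing induces a parallel nondegenerate sesquilinear pairing $\mathcal L_\nabla\times\mathcal L_{\nabla^\dagger}\to\mathbb C$.*

*Proof.* For the projected connections, the gluing map has logarithmic derivative $-\operatorname{tr}((U^+)^{-1}\dot U^+)$. Taking traces on $W_{(b,c)}$,
$$\operatorname{tr}((U^+)^{-1}\dot U^+)=\operatorname{tr}((D^+)^{-1}\dot D^+)-\tfrac12d\log\det(D^-D^+)=\tfrac12\operatorname{Str}(D^{-1}\dot D)=\beta_c-\beta_b .$$
This proves the first claim.

The operators $D$ of $\nabla$ and $\nabla^\dagger$ are adjoint, and so are their spectral projectors. Hence the two bundles $W_b$ are in perfect duality, compatibly with the projected connections. The pairing respects the gluing because $U^2=1$. Finally, taking adjoints reverses the order of the odd operators $D$ and $\dot D$, which changes the sign of the supertrace. So $\overline{\beta_b(\nabla^\dagger)}=-\beta_b(\nabla)$, and the pairing is parallel. ∎

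Suppose $\nabla$ is unitary. Then $V=V^\dagger$, and the pairing is a Hermitian metric on $\mathcal L$. Since $M$ is Kähler, $D$ is the twisted spin$^c$ Dirac operator for a constant multiple of the metric of $M$.

In this case $\mathcal L$ is the Bismut–Freed line bundle [BF] with fibre $\operatorname{Det}\ker D$. Indeed, that bundle is glued by $D^+$ instead of $U^+$, and its connection is
$$\nabla^{\rm pr}-\operatorname*{FP}_{z=0}\operatorname{Tr}\big(D\dot Df_{z+1}(D^2)\,|\,A^{\rm even}\big)=\nabla^{\rm pr}+\beta_b-\tfrac12d\log\rho_b ,$$
where $\rho_b$ is the zeta determinant of $D^-D^+$ above $b$. Multiplication by $\rho_b^{-1/2}$ identifies it with $\mathcal L$, respecting metrics and connections.

**Proposition 5.** *For every loop $\ell$, unitary or not, the holonomy of $\mathcal L$ is $\exp(2\pi i\,\mathrm{CS}_{\rm RR}(\ell))$.*

*Proof.* First let $\ell$ be unitary. Give $S^1$ its bounding spin structure, and let $\xi$ be the reduced eta invariant of the twisted spin$^c$ Dirac operator of $M\times S^1$. The holonomy theorem ([BF]; in this form, [F, Theorem 22]) says that the holonomy is the limit of $e^{2\pi i\xi}$ as the length of the circle tends to infinity.

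Choose $Z$ as in §2.2, with unitary connections and a metric that is a product near the boundary. By [APS],
$$\xi\equiv\int_Z\widehat A(Z)\,e^{c_1(TZ)/2}\operatorname{ch}(V)\pmod{\mathbb Z}.$$
On the boundary, the Levi-Civita connection and $\nabla^T\oplus\text{trivial}$ differ only on a summand pulled back from $S^1$. The Pontryagin transgression forms of that summand vanish for degree reasons. So the integral equals $\int_Z\operatorname{Td}(TZ)\operatorname{ch}(V)$, for every length of the circle. This proves the unitary case.

In general, choose a metric on $V$ and write $\nabla=\nabla^u+\psi$, with $\nabla^u$ unitary and $\psi$ a 1-form with Hermitian values. Consider $\nabla^u+w\psi$ for $w\in\mathbb C$. Its invariant $\mathrm{CS}_{\rm RR}$ is polynomial in $w$, by transgression.

Its holonomy is entire in $w$. To see this near a given $w$, cover $S^1$ by finitely many arcs with admissible cutoffs $b$. The projectors, the gluing maps and the forms $\beta_b$ are then holomorphic in $w$. The asserted identity holds for $w\in i\mathbb R$, where the connection is unitary. Hence it holds at $w=1$. ∎

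## 4. Connections with integrable (0,1)-part

**Proposition 6.** *Let $E$ be holomorphic. For every connection $\nabla$ with $\nabla^{0,1}=\bar\partial_E$ there is a canonical isomorphism $\varphi_\nabla:\lambda(E)\to\mathcal L_\nabla$ with the following properties.*

1. *For fixed $s\in\lambda(E)$, the section $\varphi_\nabla(s)$ is parallel along every segment of such connections.*
2. *For every pair, $Q_h(s,s')=\big(\varphi_{\nabla_h}s,\ \varphi_{\nabla_h^\dagger}s'\big)$.*

*Proof.* We have $\bar\partial^2=0$, so $\Delta$ commutes with $\bar\partial$. In general $\delta^2\neq0$, and $D^2=\Delta+\delta^2$.

*Step 1: a filtration preserved by $D$.* Let $B^q\subset Z^q\subset A^q$ be the exact and the closed forms. Filter $A^\bullet$ by
$$\Phi_{2q}=A^{<q}\oplus B^q,\qquad\Phi_{2q+1}=A^{<q}\oplus Z^q .$$
The successive quotients are $H^q(M,E)$ and $G^q=(A^q/Z^q)\oplus B^{q+1}$. Identify $A^q/Z^q$ with $B^{q+1}$ by $\bar\partial$. Then $G^q$ consists of two copies of $B^{q+1}$, of parities $q$ and $q+1$.

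Both $\bar\partial$ and $\delta$ preserve the filtration and act by zero on $H^q$. Since $\bar\partial\delta=\Delta$ on exact forms,
$$D|_{G^q}=\begin{pmatrix}0&\Delta\\1&0\end{pmatrix}. \tag{2}$$

The operator $D^2$ is triangular with respect to the degree, with diagonal $\Delta$. So the two have the same spectrum. Their resolvents differ by operators that lower the degree by at least two. Such operators preserve $\Phi$ and act by zero on its quotients. Thus $P_b$ and $f_z(D^2)$ preserve $\Phi$, and they induce the corresponding functions of $\Delta$ on the quotients.

*Step 2: traces.* The Hodge decomposition for an auxiliary metric on $E$ splits $\Phi$ by pseudodifferential projections of order zero. So, for a pseudodifferential operator of sufficiently negative order that preserves $\Phi$, the supertrace is the sum of the supertraces on the quotients.

Let $C$ be such an operator that preserves the degree, commutes with $\bar\partial$, and acts by zero on cohomology. Its traces on $A^q/Z^q$ and on $B^{q+1}$ are equal, by cyclicity of the trace applied to $\bar\partial$ and its Green inverse. Hence $\operatorname{Tr}(C|A^q)=\operatorname{Tr}(C|B^q)+\operatorname{Tr}(C|B^{q+1})$, and
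$$\sum_q(-1)^qq\operatorname{Tr}(C|A^q)=\sum_q(-1)^q\operatorname{Tr}(C|B^q). \tag{3}$$

*Step 3: definition of $\varphi_\nabla$.* Let $B^q_b$ and $B^q_{(b,c)}$ be the spectral subspaces of $\Delta$ in $B^q$. By Step 1,
$$\operatorname{gr}W_b=H^\bullet(M,E)\oplus\bigoplus_q\big(B_b^{q+1}\oplus B_b^{q+1}\big).$$
Stabilisation by the identity maps of the spaces $B_b^{q+1}$ gives an isomorphism
$$\varphi_b:\lambda(E)\to\operatorname{Det}(\operatorname{gr}W_b)=\operatorname{Det}W_b .$$
When $\delta^2=0$, this is the usual isomorphism for the complex $W_b$, and it fixes the sign convention of §2.1. Define
$$\varphi_\nabla=e^{-\zeta_b'(0)/2}\,\varphi_b .$$

We check that this is independent of $b$. By (2), $U^+$ acts on the $q$-th piece of $\operatorname{gr}W_{(b,c)}$ as $\Delta^{-1/2}$ if $q$ is even, and as $\Delta^{1/2}$ if $q$ is odd. So the gluing map sends $\varphi_b(s)$ to
$$\exp\Big(\tfrac12\sum_q(-1)^q\operatorname{tr}\big(\log\Delta\,|\,B^{q+1}_{(b,c)}\big)\Big)\varphi_c(s).$$
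By (3), $\zeta_b(z)-\zeta_c(z)=\sum_q(-1)^q\operatorname{tr}(\Delta^{-z}|B^q_{(b,c)})$. The displayed factor is therefore $e^{(\zeta_b'(0)-\zeta_c'(0))/2}$, as required.

For $\nabla_h^\dagger$, the number $\zeta_b'(0)$ is the complex conjugate of that for $\nabla_h$. Property 2 now follows from the definition of $Q_h$.

*Step 4: parallelism.* Along a segment as in property 1, the operator $\bar\partial$ and the filtration are constant. The projected connection preserves the filtration of $W_b$. On $H^q$ it is trivial, because $P_b$ acts there as the identity. On the two copies of $B_b^{q+1}$ it induces the same connection. Thus $\nabla^{\rm pr}\varphi_b(s)=0$.

The operator $D\dot D$ vanishes on $H^q$. By (2), it acts on $G^q$ as $\operatorname{diag}(0,\dot\Delta)$. Apply Step 2 with $C=\dot\Delta f_{z+1}(\Delta)$. For $\operatorname{Re}z\gg0$ we get
$$\begin{aligned}\operatorname{Str}\big(D\dot Df_{z+1}(D^2)\big)&=\sum_q(-1)^q\operatorname{Tr}\big(\dot\Delta f_{z+1}(\Delta)\,|\,B^q\big)\\&=\sum_q(-1)^qq\operatorname{Tr}\big(\dot\Delta f_{z+1}(\Delta)\,|\,A^q\big)=-\frac{\dot\zeta_b(z)}z .\end{aligned}$$
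Taking constant terms at $z=0$ gives
$$\beta_b=\tfrac12\dot\zeta_b'(0). \tag{4}$$
This cancels the logarithmic derivative of $e^{-\zeta_b'(0)/2}$ and proves property 1. ∎

### Proof of Theorem 2

Give $E$ and $F$ arbitrary Hermitian metrics. By property 2, $\varphi_{\nabla^E}$ and $\varphi_{\nabla^F}$ are isometries for the Quillen metrics. The metric of $F$ identifies $(F^\dagger,(\nabla^F)^\dagger)$ with $(F,\nabla^F)$. So parallel transport along any unitary path $\upsilon$ from $(E,\nabla^E)$ to $(F^\dagger,(\nabla^F)^\dagger)$ defines an isometry $\Pi_\upsilon:\lambda(E)\to\lambda(F)$.

Transport $\varphi_{\nabla^E}(s)$ along the path $\gamma_h$ of §2.3. By property 1, it reaches $\varphi_{\nabla_h}(s)$ after the first segment. There its pairing with $\varphi_{\nabla_h^\dagger}(s')$ is $Q_h(s,s')$.

Along the second segment, the connections $\nabla^\dagger$ have constant (0,1)-part $\bar\partial_F$. So $\varphi_{\nabla^\dagger}(s')$ is parallel. By Lemma 4, the transported vector pairs at the end with $\varphi_{\nabla^F}(s')$ to give $Q_h(s,s')$. Proposition 5 compares transport along $\gamma_h$ and along $\upsilon$, and gives
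$$Q_h(s,s')=\exp\big(2\pi i\,\mathrm{CS}_{\rm RR}(\gamma_h\upsilon^{-1})\big)\,(\Pi_\upsilon s,s')_Q . \tag{5}$$
Here $\gamma_h\upsilon^{-1}$ is $\gamma_h$ followed by the reverse of $\upsilon$. With the metrics of §2.4 and $\upsilon=[\nabla_0,\nabla_1]$, this loop bounds $M\times\triangle$. This proves (a).

For (b), transport $\varphi_{\nabla_h}(s)$ around $\ell(h,h')$. After the first segment it is $\varphi_{\nabla_{h'}}(s)$, whose pairing with $\varphi_{\nabla_{h'}^\dagger}(s')$ is $Q_{h'}(s,s')$. Along the second segment, $\varphi_{\nabla^\dagger}(s')$ is again parallel. So the final vector pairs with $\varphi_{\nabla_h^\dagger}(s')$ to give $Q_{h'}(s,s')$. The holonomy is therefore $Q_{h'}/Q_h$, and Proposition 5 applies. ∎

## 5. The arithmetic theorem

**Proposition 7.** *The number $\langle P(\mathbf E)\rangle$, and its lift when $K$ is totally imaginary, is independent of all choices. The invariant $\mathrm{CS}_P(\ell(h,h^\sigma))$ is real. If $E=F$ and $h$ is a $\sigma$-invariant Hermitian metric, then $\langle P(\mathbf E)\rangle=2\,\widehat{\deg}\,\widehat P(E,h)$.*

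*Proof.* *Step 1: $v_P$ is well defined.* Let $\ell$ be a loop closing $\gamma$. Its invariant has the same imaginary part as the integral of the transgression form from any unitary connection to the given one. Choose the unitary connection to equal the given one on the closing path. The integrand then vanishes there, and the choice over $\gamma$ can be made independently of the closing path.

This proves that $v_P(\gamma)$ is well defined. It also shows that $v_P$ is additive when paths are joined at a Hermitian end. Since $\dagger$ conjugates Chern forms, $v_P(\gamma^\dagger)=-v_P(\gamma)$.

*Step 2: a vanishing statement.* Consider a family of connections with constant (0,1)-part $\bar\partial_E$, trivial in the parameter directions. Its curvature lies in the ideal generated by the (1,0)-forms of $M$, and so does the curvature of $T$. The $(n+1)$-st power of this ideal is zero, so $P$ vanishes on the family. By Stokes' theorem, replacing a portion of a loop of this kind by another with the same endpoints does not change $\mathrm{CS}_P$. The same holds after applying $\dagger$.

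*Step 3: Bott–Chern classes.* For invariant metrics $g_0,g_1$ on $E$, we claim that
$$v_P([\nabla^{g_0},\nabla^{g_1}])=\widehat{\deg}\,\widehat P(E,g_1)-\widehat{\deg}\,\widehat P(E,g_0). \tag{6}$$
This is a form of the relation between Bott–Chern classes and differential characters observed in [GS3].

Join the metrics by a family $g_t$ that is constant near the ends. Let $R_t$ be the curvature and $N_t=g_t^{-1}\dot g_t$. The variation formula for Bott–Chern classes ([BGS, I], [GS1]) says that the right side of (6) is $-I/2$, where $I$ is the real number
$$I=\int_0^1dt\int_M\frac{\partial}{\partial\varepsilon}\Big|_{\varepsilon=0}P\Big(\frac i{2\pi}R_t+\varepsilon N_t\Big).$$

By Step 2, we may replace the segment by the path $\nabla^{g_t}$. On $M\times[0,1]^2$, oriented by $du\wedge dt$, consider the connection $\nabla^{g_t}+\frac12(1-u)N_t\,dt$. It is our path at $u=1$, and it is unitary for $g_t$ at $u=0$. The only term of its curvature that contains $du$ is $-\frac12N_t\,du\wedge dt$. So the integral of $P$ is $-\frac i{4\pi}I$, and the left side of (6) is also $-I/2$.

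*Step 4: change of metrics.* Replace $g_0$ by $g_1$ on $E$. By Steps 1 and 2, $v_P(\gamma_h)$ decreases by $v_P([\nabla^{g_0},\nabla^{g_1}])$. By (6), the sum (1) is unchanged. Replacing $g_0$ by $g_1$ on $F$ appends the path $[\nabla^{g_0},\nabla^{g_1}]^\dagger$, and the same cancellation occurs.

*Step 5: conjugation.* Let $Z$ bound $\ell(h,h^\sigma)|_{M_\tau}$. Conjugate its stable complex structure and its bundles. The orientation is multiplied by $(-1)^{n+1}$, and the form $P$ becomes $(-1)^{n+1}\overline P$. The new boundary is $\ell(h^\sigma,h)|_{M_{\bar\tau}}$ traversed backwards, since conjugation of the disc reverses the circle. Up to base point, this loop is $\ell(h,h^\sigma)|_{M_{\bar\tau}}$. Hence
$$\mathrm{CS}_P\big(\ell(h,h^\sigma)|_{M_{\bar\tau}}\big)=\overline{\mathrm{CS}_P\big(\ell(h,h^\sigma)|_{M_\tau}\big)} .$$
So the total invariant is real. In the totally imaginary case, the lift is independent of $M^+$ and reduces to (1).

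In the Hermitian case, take $h$ as the metric on both bundles. Then $\gamma_h$ and $\ell(h,h^\sigma)$ are constant, which gives the last assertion. ∎

The numbers $\langle P\rangle$ are additive in $P$. They obey the usual Chern class identities for direct sums and tensor products of pairs. Indeed, segments, unitary paths, extensions over $Z$ and the Gillet–Soulé classes are all compatible with these operations.

### Proof of Theorem 1

Choose invariant metrics on $E$ and $F$. The arithmetic Riemann–Roch theorem [GS2, Theorem 7] states that
$$\sum_{\mathfrak p}\operatorname{ord}_{\mathfrak p}(s)\log N\mathfrak p-\sum_\tau\log\|s\|_{Q,\tau}=\widehat{\deg}\,\widehat{\mathrm{RR}}(\overline E)-\frac12\int_M\operatorname{ch}(E)\operatorname{Td}(T)R(T),$$
and likewise for $F$. The two integrals are equal, because $E$ and $F$ are isomorphic as smooth bundles. Taking absolute values in (5) on each $M_\tau$ gives
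$$-\sum_\tau\log|Q_{h,\tau}(s,s')|=-\sum_\tau\log\big(\|s\|_{Q,\tau}\|s'\|_{Q,\tau}\big)+v_{\rm RR}(\gamma_h).$$
These three identities prove that the real parts in Theorem 1 agree.

For the imaginary parts, put $q(h)=\prod_\tau Q_{h,\tau}(s,s')$. The sections $s,s'$ are defined over $K$ and the Kähler metric is invariant. Transport of structure by $\sigma$ therefore gives
$$Q_{h^\sigma,\bar\tau}(s,s')=\overline{Q_{h,\tau}(s,s')}. \tag{7}$$
So $q(h^\sigma)=\overline{q(h)}$. By Theorem 2(b),
$$e^{-2i\arg q(h)}=\frac{q(h^\sigma)}{q(h)}=\exp\big(2\pi i\,\mathrm{CS}_{\rm RR}(\ell(h,h^\sigma))\big).$$
Thus $\operatorname{Im}\deg^\sharp\lambda(\mathbf E)=-\arg q(h)\equiv\pi\,\mathrm{CS}_{\rm RR}(\ell(h,h^\sigma))$ modulo $\pi$, as required.

If $K$ is totally imaginary, let $q^+$ be the product over the $M_\tau$ in $M^+$. By (7), $q(h)=q^+(h)\overline{q^+(h^\sigma)}$. Theorem 2(b) then gives
$$-\arg q(h)\equiv\arg\frac{q^+(h^\sigma)}{q^+(h)}\equiv2\pi\operatorname{Re}\mathrm{CS}_{\rm RR}\big(\ell(h,h^\sigma)|_{M^+}\big)\pmod{2\pi}.\qquad∎$$

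### Comparison with the theorem of Freixas i Montplet and Wentworth

Let $n=1$. A rigidified conjugate pair $L^\sharp$ in the sense of [FW] consists of line bundles $L,L^c$ on $\mathcal X$, with flat connections of inverse holonomy on $L_\tau$ and $L^c_{\bar\tau}=\overline{L^c_\tau}$. Let $h$ be the flat pairing that equals 1 on the rigidifications. This gives an arithmetic pair $\mathbf L=(L,L^c,h)$. By [FW, Theorem 1.2], their degree $\deg^\sharp\lambda(L^\sharp)_Q$ is our $\deg^\sharp\lambda(\mathbf L)$.

**Proposition 8.** *The intersection numbers of [FW] satisfy, in $\mathbb C/\pi i\mathbb Z$,*
$$(L^\sharp,N^\sharp)=\langle c_1(\mathbf L)c_1(\mathbf N)\rangle,\qquad(L^\sharp,\overline\omega)=-\langle c_1(\mathbf L)c_1(T)\rangle .$$

*Proof.* Deligne [D] gives an isomorphism
$$\langle L,N\rangle\cong\lambda(L\otimes N)\otimes\lambda(L)^{-1}\otimes\lambda(N)^{-1}\otimes\lambda(\mathcal O).$$
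It commutes with base change and is an isometry for Hermitian bundles. Apply it to $(L,N)$ and to $(L^c,N^c)$.

On each $M_\tau$, the intersection logarithm and the Quillen logarithms depend holomorphically on the two holonomy characters [FW, §§4.2 and 6]. They correspond, modulo $\pi i$, when both characters are unitary. These characters form a maximal totally real submanifold of the connected manifold $(\mathbb C^\times)^{4g}$, so the logarithms correspond everywhere. Hence
$$(L^\sharp,N^\sharp)=\deg^\sharp\lambda(\mathbf L\otimes\mathbf N)-\deg^\sharp\lambda(\mathbf L)-\deg^\sharp\lambda(\mathbf N)+\deg^\sharp\lambda(\mathcal O).$$
By Theorem 1, the right side is $\langle c_1(\mathbf L)c_1(\mathbf N)\rangle$.

Next, [FW, Theorem 1.1] and Theorem 1 give
$$(L^\sharp,L^\sharp)-(L^\sharp,\overline\omega)=2\deg^\sharp\lambda(\mathbf L)-2\deg^\sharp\lambda(\mathcal O)=\langle c_1(\mathbf L)^2+c_1(\mathbf L)c_1(T)\rangle .$$
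The second identity follows from the first. ∎

In both theorems, the terms not involving $L$ come from the Gillet–Soulé formula for $\mathcal O$. So, for flat line bundles on arithmetic surfaces, Theorem 1 multiplied by 12 is the formula of [FW, Theorem 1.3].

## 6. Proof of Theorem 3

We recall the unitary theory for the fibration $p$, with horizontal spaces orthogonal to the fibres. For unitary connections, the lines $\mathcal L$ form a smooth Hermitian bundle with the Bismut–Freed connection. Its curvature is $-2\pi i\,[p_*(\operatorname{Td}(T)\operatorname{ch})]^{(2)}$ ([BF], [BGS, II]).

For the Chern connection of a Hermitian holomorphic bundle $E$, two more facts are proved in [BGS, II and III]. The fibrewise operator $\bar\partial$ is parallel in the (0,1)-directions of $S$. Also, $\varphi_b$ is smooth and identifies the holomorphic structure of $\lambda(E)$ with the (0,1)-part of $\nabla^{\rm pr}$. The computation (4) thus applies in the (0,1)-directions and shows that $\varphi$ respects (0,1)-parts. Being an isometry, $\varphi$ identifies $\nabla^Q$ with the Bismut–Freed connection.

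Define $\nabla_0,\nabla_1$ on $\mathcal M$ as in §2.4. Apply these facts to the segment $[\nabla_0,\nabla_1]$ over $S\times[0,1]$. They show that $\Pi$ is smooth, and that it pulls back the Chern connection of $\lambda(F)$ to $\nabla^Q-2\pi i\,c(\nabla_0,\nabla_1)$.

The function $\kappa$ on $S$ is smooth. By Theorem 2(a), $Q_h$ is smooth, and for holomorphic frames $s,s'$,
$$\frac{\nabla_{Q_h}s}{s}=\partial\log Q_h(s,s')=2\pi i\,\partial\kappa+\frac{\nabla^Qs}s-2\pi i\,c(\nabla_0,\nabla_1)^{1,0}.$$
Stokes' theorem on $\triangle$ gives
$$d\kappa=c(\nabla_0,\nabla_1)-c(\nabla_0,\nabla_h)-c(\nabla_h,\nabla_1).$$

Along $[\nabla_0,\nabla_h]$, every term of the curvature contains a (1,0)-form of $\mathcal M$. So the $(2n+1)$-form whose fibre integral is $c(\nabla_0,\nabla_h)$ has holomorphic degree at least $n+1$. Hence $c(\nabla_0,\nabla_h)$ has type (1,0). Symmetrically, $c(\nabla_h,\nabla_1)$ has type (0,1). Substitution gives the first formula of the theorem. The second follows from it, because
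$$dc(\nabla_0,\nabla_h)=\big[p_*\big(\operatorname{Td}(T)(\operatorname{ch}\nabla_h-\operatorname{ch}\nabla_0)\big)\big]^{(2)}.\qquad∎$$

## 7. An explicit formula for flat bundles

A semisimple flat bundle on $M$ has a harmonic metric [Co, Si]. For this metric, $\nabla=\nabla^u+\theta+\theta^*$, where $\nabla^u$ is unitary, $\theta$ has type (1,0), and
$$\theta\wedge\theta=0,\qquad\nabla^u\theta=0,\qquad(\nabla^u)^2=-[\theta,\theta^*].$$

**Corollary 9.** *For a semisimple flat bundle with its harmonic metric,*
$$Q_h(s,s')=\exp\Big(-\sum_{k=1}^na_k\int_M\operatorname{Td}(T)\operatorname{tr}\big[(\tfrac i{2\pi}\theta\wedge\theta^*)^k\big]\Big)\,(\Pi s,s')_Q,$$
*where*
$$a_k=\frac1{2\,(k-1)!}\int_{[-1,1]^2}(xy-1)^{k-1}dx\,dy .$$
*In particular $a_1=2$, $a_2=-2$ and $a_3=10/9$.*

*Proof.* The triangle $\triangle$ lies in the plane of connections $\nabla^u+x\theta+y\theta^*$. Its vertices are $(-1,1)$, $(1,1)$, $(1,-1)$, in clockwise order. The total curvature is
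$$(xy-1)[\theta,\theta^*]+dx\wedge\theta+dy\wedge\theta^*.$$
The form $[\theta,\theta^*]$ commutes with $\theta$ and $\theta^*$, and $\operatorname{tr}[(\theta^*\theta)^k]=-\operatorname{tr}[(\theta\theta^*)^k]$. So the part of $\operatorname{ch}_{k+1}$ containing $dx\wedge dy$ is
$$-\frac i{2\pi}\,\frac{(xy-1)^{k-1}}{(k-1)!}\,dx\wedge dy\wedge\operatorname{tr}\big[(\tfrac i{2\pi}\theta\wedge\theta^*)^k\big].$$
By the symmetry $(x,y)\mapsto(-x,-y)$, the integral of $(xy-1)^{k-1}dx\wedge dy$ over $\triangle$ is $-\frac12$ times its integral over the square. Now apply Theorem 2(a). ∎
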